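# Finite size corrections to the optimal matching cost on flat tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu_n,\nu_n$ be the empirical measures of two independent uniform samples of size $n$ on a flat torus $\mathbb R^d/\Lambda$ of volume one, and let $\mathfrak r(\Lambda)$ be the regular part at the origin of the Green function of this torus. We prove that
$$n\,\mathbb EW_2^2(\mu_n,\nu_n)=\begin{cases}\dfrac{\log n}{2\pi}+c+2\mathfrak r(\Lambda)+o(1),&d=2,\\[2mm] c'\,n^{1/3}+2\mathfrak r(\Lambda)+o(1),&d=3,\end{cases}$$
with constants $c,c'$ that do not depend on $\Lambda$. This settles a conjecture of Caracciolo, Lucibello, Parisi and Sicuro in dimensions two and three. For the distance between $\mu_n$ and the uniform distribution, we prove the corresponding expansion in every dimension $d\ge2$, with a polynomial error bound.

**Keywords:** optimal matching, Wasserstein distance, Epstein zeta function, concentration inequalities.

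## 1. Introduction

Let $\Lambda\subset\mathbb R^d$, $d\geq 2$, be a lattice of covolume one. Let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be i.i.d. uniform points of $\mathbb R^d/\Lambda$, and let $\mu_n,\nu_n$ be the empirical measures of the two samples. Then
$$nW_2^2(\mu_n,\nu_n)=\min_{\sigma}\sum_{i=1}^n{\rm dist}^2(X_i,Y_{\sigma(i)})$$
is the cost of the random Euclidean assignment problem. We determine its expectation, and that of its one-sample version $nW_2^2(\mu_n,{\rm Leb})$, up to an error tending to zero. The geometry of the torus enters through a single number.

**Definition 1.** Let $\mathcal G$ be the mean zero solution of $-\Delta\mathcal G=\delta_0-1$ on $\mathbb R^d/\Lambda$. Let $\Phi$ be the fundamental solution of $-\Delta$ in $\mathbb R^d$, with $\Phi(x)=-\frac1{2\pi}\log|x|$ for $d=2$. The *Robin constant* of $\Lambda$ is $\mathfrak r(\Lambda):=\lim_{x\to0}(\mathcal G(x)-\Phi(x))$.

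Using a formal linearization of the Monge–Ampère equation, Caracciolo, Lucibello, Parisi and Sicuro [9] conjectured that, for $\Lambda=\mathbb Z^d$,
$$n\,\mathbb EW_2^2(\mu_n,\nu_n)=\frac{\log n}{2\pi}\mathbf 1_{\{d=2\}}+c_d\,n^{1-2/d}+2\mathfrak r(\Lambda)+o(1).\tag{1.1}$$
For $d\ge3$ they expressed the constant term as a value of the Epstein zeta function. Its dependence on the domain for $d=2$ was predicted by Benedetto et al. [7].

In the plane, the order $\log n$ is due to Ajtai, Komlós and Tusnády [1], and its coefficient to Ambrosio, Stra and Trevisan [3]. Ambrosio and Glaudo [2] bounded the next term by $O(\sqrt{\log n\log\log n})$. Goldman, Huesmann and Otto [15] improved this to $O(\log\log n)$ for one sample. See also [4] for recent work on the planar problem.

For $d\ge3$, existence of the leading constant and its dependence on boundary conditions are studied in [6, 17, 19, 22]. Feng and Mordant [12] and Feng [11] found the limit laws of the one-sample cost centered at its expectation. To our knowledge, the constant term of this expectation has not been identified in any dimension $d\ge 2$.

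We prove (1.1) for all flat tori of dimensions two and three. We also prove that, in every dimension $d\geq 2$,
$$n\,\mathbb EW_2^2(\mu_n,{\rm Leb})=\frac{\log n}{4\pi}\mathbf 1_{\{d=2\}}+c_d'\,n^{1-2/d}+\mathfrak r(\Lambda)+O\big(n^{-1/d}\log^Cn\big).\tag{1.2}$$
The two-sample conjecture for $d\ge4$ is not proved here.

The approach comes from the work of Koltchinskii and Lounici [21] on spectral projectors. They split a squared error into the squared norm of a linear term and a remainder, and they use the fact that the remainder *varies* with the data much less than its size suggests. In our problem the remainder contributes to $c_dn^{1-2/d}$, so it cannot be discarded. We show that it is so insensitive to the data that its expectation is additive when tori are cut and glued. The constant term can then be read off from the linear term alone.

Throughout, $a\lesssim b$ means $a\le Cb$, and $a\preceq b$ means $a\le C(\log n)^Cb$. An event has *overwhelming probability* if its complement has probability $O(n^{-p})$ for every $p$. All the variables we integrate are bounded by powers of $n$, so such complements are ignored in expectations. We always assume that $n$ is large.

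## 2. Preliminaries

### 2.1. The linear term and the remainder

We rescale to unit density. From now on $\Lambda$ has integer covolume $n$, $T:=\mathbb R^d/\Lambda$ and $L:=n^{1/d}$. We fix a basis $\tau_1,\dots,\tau_d$ of $\Lambda$. All constants are uniform as long as $L^{-1}(\tau_1,\dots,\tau_d)$ stays in a compact subset of $GL_d(\mathbb R)$.

Let $\alpha\in\{1,2\}$ be the number of samples, and let $\mu:=\sum_i\delta_{X_i}$. Put $\nu:={\rm Leb}$ if $\alpha=1$ and $\nu:=\sum_j\delta_{Y_j}$ if $\alpha=2$. Let $F=F(\mu,\nu)$ be the optimal transport cost for $c(x,y):=\frac12{\rm dist}^2(x,y)$. The left sides of (1.1) and (1.2) become $2L^{-2}\mathbb EF$.

A *potential* is a periodic function $\varphi$ such that $\psi(x):=|x|^2/2-\varphi(x)$ is convex and the optimal plans, lifted to $\mathbb R^d$, are carried by the graph of $\partial\psi$. By Kantorovich duality, potentials exist, and for all $\mu'$ of mass $n$,
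$$F(\mu',\nu)\ge F(\mu,\nu)+\int\varphi\,d(\mu'-\mu).\tag{2.1}$$
If $b\in\partial\psi(a)$, we call $v=a-b$ a *slope* of $\varphi$ at $a$. It satisfies
$$\varphi(x)-\varphi(a)\le v\cdot(x-a)+\tfrac12|x-a|^2=\tfrac12|x-b|^2-\tfrac12|v|^2 .\tag{2.2}$$

Fix a smooth radial probability density $\eta$ supported in the unit ball. Let $K$ be the Green function of $T$ convolved with $\eta$:
$$K(x)=n^{-1}\sum_{q\ne0}\hat\eta(q)|q|^{-2}e^{iq\cdot x},$$
where $q$ runs over the frequencies of $T$. We have $|K|\lesssim\log n$ and $|D^jK(x)|\lesssim(1+|x|)^{2-d-j}$ for $j=1,2$. By Plancherel's identity, every matrix valued measure $S$ satisfies
$$\|D^2K*S\|_2\le\|\eta*S\|_2,\qquad D^2K*S:=\textstyle\sum_{k,l}\partial_k\partial_lK*S_{kl}.\tag{2.3}$$
Here $\|\cdot\|_2$ is the norm of $L^2(T,dx)$. The linearized potential, its energy and the remainder are
$$u:=K*(\mu-\nu),\qquad Q:=\frac12\int u\,d(\mu-\nu),\qquad R:=F-Q.$$

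### 2.2. Bounds on the displacement

We use the minimax matching bounds of Leighton–Shor and Shor–Yukich in the form of [13, Theorem 1.1]: for every $p$, $W_\infty(\mu,{\rm Leb})\le C_p(\log n)^{3/4}$ outside an event of probability $O(n^{-p})$. Hence, with overwhelming probability,
$$W_\infty(\mu,{\rm Leb})\lesssim\log n,\qquad W_\infty(\nu,{\rm Leb})\lesssim\log n.\tag{2.4}$$
Under (2.4), unit balls contain $\preceq1$ sample points and $|\nabla u|\preceq1$. Property (2.4) survives moving a bounded number of atoms, or parts of atoms, to arbitrary places. Indeed, the mass can be passed along a chain of sample points with gaps $O(\log n)$.

The next lemma follows the harmonic approximation scheme of Goldman, Huesmann and Otto [14]. Related moment bounds are obtained in [16]. We include a proof because we need a deterministic version.

**Lemma 1.** *Let $\mu,\nu$ be any measures on $T$ within $W_\infty$-distance $w\ge1$ of ${\rm Leb}$. Then all slopes of any potential are $\lesssim w\log n$.*

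*Proof.* Gluing three plans gives a periodic measure $\Gamma$ on quadruples $(x,a,b,y)\in(\mathbb R^d)^4$. Its $x$- and $y$-marginals are Lebesgue measure, and it is carried by the set where $|a-x|\le w$, $|b-y|\le w$, $b\in\partial\psi(a)$. Put $v:=a-b$, and write ${\rm avg}_B$ for the $\Gamma$-average over $\{x\in B\}$.

If $v'$ is a slope at $a'$, monotonicity of $\partial\psi$ gives $(v'-v)\cdot(a'-a)\le|a'-a|^2$. Use this for $x$ within $r/4$ of $a'-r(v'-t)/|v'-t|$. It follows that, for $t\in\mathbb R^d$ and $r\ge4w$,
$$|v'-t|\lesssim r+{\rm avg}_{B(a',2r)}|v-t|.\tag{2.5}$$

*Claim.* There are $\vartheta,\varepsilon\in(0,1)$, depending only on $d$, with the following property. If $w\le\varepsilon\lambda\le\varepsilon^2r$ and ${\rm avg}_{B(z,r)}|v-t|^2\le\lambda^2$, then ${\rm avg}_{B(z,\vartheta r)}|v-t'|^2\le\lambda^2$ for some $t'$.

Periodicity plays no role in the claim. We may therefore translate, dilate, and replace $(b,y,\varphi)$ by $(b+t,y+t,\varphi-t\cdot x)$. If the claim fails for a given $\vartheta$ and all $\varepsilon$, we get a sequence of counterexamples with $z=t=0$, $r=1$, $\lambda\to0$ and $w=o(\lambda)$. Write $B_s:=B(0,s)$.

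By (2.5) with radius $4w$, we have $\int_{B_{3/4}}|\nabla\varphi|^2\lesssim\lambda^2$. By (2.5) with radius $\lambda^{1/d}$, all slopes on $B_{3/4}$ are $o(1)$. Also, $y\in B_{1/2}$ forces $a\in B_{3/4}$, since otherwise monotonicity would fail between $a$ and $b+v/(8|v|)$. Thus $|x-y|=o(1)$ whenever $x$ or $y$ is in $B_{1/2}$.

After adding constants and passing to a subsequence, $\varphi/\lambda\to U$ in $L^2(B_{3/4})$, with $\int|\nabla U|^2\lesssim1$. We may also assume that the conditional mean of $v/\lambda$ given $x$ converges weakly to some $V$. Applying (2.2) first at $a$ and then at $x$ gives
$$\varphi(x+h)-\varphi(x)\le v\cdot h+|h|^2+\mathcal E,\qquad \tfrac12|v|^2\le\varphi(x)-\varphi(y)+\mathcal E.\tag{2.6}$$
Here $\mathcal E:=w|v|+w|\nabla\varphi(x)|+2w^2$ has integral $o(\lambda^2)$ over $\{x\in B_{3/4}\}$.

Take $h=\delta\lambda e$ with $|e|=1$. The first inequality yields $\partial_eU\le V\cdot e+\delta$ for all $e$ and $\delta>0$, so $V=\nabla U$. For $\theta\in C_c^\infty(B_{1/2})$, the difference
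$$\theta(y)-\theta(x)=-\nabla\theta(x)\cdot v+o(|v|)+O(w)$$
has $\Gamma$-integral zero. Hence $U$ is harmonic in $B_{1/2}$.

Shifting by $t'=\lambda\nabla U(0)$ and adding a constant, we may assume $U(0)=0$ and $\nabla U(0)=0$. Let $\theta$ be a cutoff equal to one on $B_{2\vartheta}$ and supported in $B_{3\vartheta}$. By the second inequality in (2.6),
$$\frac1{2\lambda^2}\int\theta(y)|v|^2d\Gamma\le\frac1{\lambda^2}\int\varphi(x)(\theta(y)-\theta(x))\,d\Gamma+o(1)\longrightarrow-\int U\,\nabla\theta\cdot\nabla U\lesssim\vartheta^{d+2}.$$
For small $\vartheta$ this is a contradiction, and the claim follows.

By optimality, the mean of $|v|^2$ over a period is at most $4w^2$. So we can start from $\lambda=Cw$, $t=0$, $r\asymp L+w$ and iterate the claim until $r\asymp w$. There are $O(\log n)$ steps, each changing $t$ by $O(w)$. Now (2.5) completes the proof. ∎

We put $\ell:=C\log^2n$, with $C$ so large that $\ell$ bounds all slopes under (2.4). Potentials are then $\ell$-Lipschitz, and no mass is moved further than $\ell$.

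## 3. Asymptotic representation of the expected cost

**Theorem 1.** *Let $\Lambda_0$ be a lattice of covolume one and $\Lambda=n^{1/d}\Lambda_0$. Suppose that either $\alpha=1$ and $d\ge2$, or $\alpha=2$ and $d\in\{2,3\}$. There is a constant $c_{d,\alpha}$, independent of $\Lambda_0$, such that*
$$\frac{2\,\mathbb EF}{L^2}=\frac{\alpha\log n}{4\pi}\mathbf 1_{\{d=2\}}+c_{d,\alpha}\,n^{1-2/d}+\alpha\,\mathfrak r(\Lambda_0)+\rho_n .$$
*For $\alpha=1$, $|\rho_n|\preceq n^{-1/d}$. For $\alpha=2$, $\rho_n=O(\log^{-p}n)$ for every $p$.*

The main ingredient is the additivity of the expected remainder. Denote $\bar R(\Lambda):=n^{-1}\mathbb ER$.

**Theorem 2.** *Fix an integer $m\ge2$, and let $\Lambda'$ be generated by $m\tau_1,\tau_2,\dots,\tau_d$.*

1. *If $\alpha=2$ and $d\in\{2,3\}$, then $|\bar R(\Lambda)-\bar R(\Lambda')|\lesssim_{m,p}L^{2-d}\log^{-p}n$ for every $p$.*
2. *If $\alpha=1$ and $d\geq2$, then $|\bar R(\Lambda)-\bar R(\Lambda')|\preceq_m L^{1-d}$.*

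Claim 1 is proved in Sections 4 and 5, and Claim 2 in Section 6.

*Proof of Theorem 1.* Double the basis vectors one at a time and sum the errors in Theorem 2. This shows that $\bar R_\infty(\Lambda):=\lim_k\bar R(2^k\Lambda)$ exists. It also shows that $L^{d-2}|\bar R(\Lambda)-\bar R_\infty(\Lambda)|$ obeys the bounds claimed for $\rho_n$.

We check that $\bar R_\infty$ is constant. By the Smith normal form, every sublattice of finite index arises by multiplying the vectors of some basis by integers. So Theorem 2 shows that $\bar R_\infty$ takes equal values on commensurable lattices of integer covolume.

On lattices of a given covolume, $\bar R_\infty$ is continuous, being a locally uniform limit of continuous functions. It is therefore constant there, because $SL_d(\mathbb Q)$ is dense in $SL_d(\mathbb R)$. Finally, any two lattices of integer covolume have sublattices of equal covolume.

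It remains to compute the linear term. We have $\mathbb EQ=\alpha nK(0)/2$ and, by scaling,
$$K(0)=\int\Phi\eta+\frac{\log L}{2\pi}\mathbf 1_{\{d=2\}}+L^{2-d}\,\mathfrak r(\Lambda_0)+O(L^{-d}).$$
The theorem follows with $c_{d,\alpha}=2\bar R_\infty+\alpha\int\Phi\eta$. ∎

## 4. Concentration of the remainder

In this section and the next, $\alpha=2$ and $d\in\{2,3\}$. The fluctuations of $Q$ are of order $L^2$, and $u$ is of order $L^{2-d/2}$. We show that the nonlinear corrections are smaller by a power of $L$.

**Theorem 3.** *Let $\gamma:=1/100$ and $\lambda:=L^{2-d/2-\gamma}$. With probability $1-O(L^{-\gamma})$ there is an $\ell$-Lipschitz potential $\varphi$ such that*
$$|R-\mathbb ER|\le L^{2-\gamma},\qquad\sum_{i}\big(|\varphi-u|(X_i)-\lambda\big)_+\le L^{3-\gamma},\tag{4.1}$$
$$\sup|u|\le\ell L^{2-d/2},\qquad\Big|\int K*\mu\,d\nu\Big|\le\ell^2L^2.\tag{4.2}$$

A configuration $(\mu,\nu)$ with these properties will be called *regular*.

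Let $\varphi_i(x)$ be the value of $F$ when $X_i$ is moved to $x$, minus its average over $x\in T$. Let $G(x,x')$ be the value of $F$ when $X_1,X_2$ are moved to $x,x'$. The next lemma uses the classical exchange property of assignments. The link between this property and tree metrics is known in discrete convex analysis [18].

**Lemma 2.** *Each $\varphi_i$ is a potential. The kernel $G$ is positive semidefinite on signed measures of total mass zero.*

*Proof.* Let $a_k$ be the least cost of matching $X_2,\dots,X_n$ to the $Y$'s other than $Y_k$. Up to a constant, $\varphi_1(x)=\min_k[c(x,Y_k)+a_k]$. We have to show that, for each edge $(X_i,Y_j)$ of an optimal matching, the minimum at $x=X_i$ is attained at $k=j$. This is clear for the edge $(X_1,Y_r)$ containing $X_1$.

Let $i\ge2$ and $k\ne j$. Delete $(X_1,Y_r)$, replace $(X_i,Y_j)$ by $(X_i,Y_k)$, and superpose a matching of cost $a_k$. In the resulting multigraph $Y_r$ and $Y_j$ have degree one, and all other vertices except $X_1$ have degree two. So it splits into a matching omitting $Y_r$ and a matching omitting $Y_j$. Hence
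$$a_r-c(X_i,Y_j)+c(X_i,Y_k)+a_k\ge a_r+a_j,$$
as required.

Next put $G_{ij}:=G(x_i,x_j)$, and superpose optimal matchings for $G_{12}$ and $G_{34}$. The alternating path from $x_1$ ends at $x_3$ or $x_4$. Exchanging its edges gives
$$G_{12}+G_{34}\ge\min(G_{14}+G_{23},\,G_{13}+G_{24}).$$
Thus $\varrho(x,x'):=G(x,x)+G(x',x')-2G(x,x')$ satisfies the four point condition, with repeated points allowed. By Buneman's theorem [8], $\varrho$ is a tree pseudometric on every finite set. It is therefore a nonnegative combination of cut metrics, and so of negative type. This is the second assertion. ∎

By translation invariance, $\mathbb EG(x,x')=\mathbb EF+g(x-x')$, where $g(x)=\sum_{q\ne0}\hat g(q)e^{iq\cdot x}$.

**Lemma 3.** *We have $0\le\hat g(q)\le\frac1{(n-1)|q|^2}$ and $\mathbb E\varrho(X_1,X_2)=2g(0)\preceq1$.*

*Proof.* The lower bound follows from Lemma 2. For the upper bound, move each $X_i$ to $X_i+t\sin(q\cdot X_i)q/|q|$. The new points have density $1-t|q|\cos(q\cdot x)+O(t^2)$ with respect to the uniform law. Since $\mathbb E(F|X_1)$ is constant, the second derivative of the expected cost at $t=0$ equals $n(n-1)|q|^2\hat g(q)/2$. Since $F-\sum_i|X_i|^2/2$ is concave, this derivative is at most $n/2$.

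By Lemmas 1 and 2, $g$ has Lipschitz constant $\preceq1$. Also, $g*\eta(0)=\sum\hat g(q)\hat\eta(q)\lesssim\log n$. Hence $g(0)\preceq1$. ∎

Put $u_i:=u-K(\cdot-X_i)$ and $e_i:=\varphi_i*\eta-u_i$. The function $e_i$ has mean zero and does not depend on $X_i$. Let $\Pi_r$ be the projection onto the frequencies $|q|>1/r$.

**Lemma 4.** *For $1\le r\le\infty$, $\ \mathbb E\|\Pi_re_1\|_2^2\preceq n\,(r\wedge L)^{2-d/2}$.*

*Proof.* Let $\zeta_i:=K*\Pi_re_i$. Almost surely, the partner of $X_i$ is $X_i-v_i$, where $v_i=\nabla\varphi_i(X_i)$. By Taylor's formula,
$$\sum_iv_i\cdot\nabla\zeta_1(X_i)=\int\zeta_1\,d(\mu-\nu)+\int D^2\zeta_1:dS,\qquad S:=\sum_iv_i\otimes v_i\int_0^1(1-t)\delta_{X_i-tv_i}\,dt.$$
We take expectations. The first integral on the right equals $\zeta_1(X_1)+\int u_1\Pi_re_1$, and $\mathbb E\zeta_1(X_1)=0$. By exchangeability, the left side has expectation
$$n\,\mathbb E[v_1\cdot\nabla\zeta_1(X_1)]-(n-1)\mathcal I,\qquad\mathcal I:=\mathbb E[v_2\cdot\nabla(\zeta_2-\zeta_1)(X_2)].$$
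Integration by parts in $X_1$ gives $n\mathbb E[v_1\cdot\nabla\zeta_1(X_1)]=\mathbb E\int(\varphi_1*\eta)\Pi_re_1$. Therefore
$$\mathbb E\|\Pi_re_1\|_2^2=\mathbb E\int(\Pi_re_1)(D^2K*S)+(n-1)\mathcal I.$$
Under (2.4), $|\eta*S|\preceq1$. So (2.3) yields $\mathbb E\|\Pi_re_1\|_2^2\preceq n(1+|\mathcal I|)$.

It remains to prove $|\mathcal I|\preceq\kappa^{1/2}$, where $\kappa:=n^{-1}\sum_{|q|>1/r}|q|^{-4}\lesssim(r\wedge L)^{4-d}$. Let $J:=\Pi_r(K*\eta)$. Since $K$ is even,
$$\nabla(\zeta_2-\zeta_1)(X_2)=\int\nabla J(X_2-x)\,[G(x,X_1)-G(x,X_2)]\,dx-\nabla\Pi_r(K*K)(X_2-X_1).$$
The last term has second moment at most $n^{-2}\sum_{|q|>1/r}|q|^{-6}\lesssim\kappa$. By the Cauchy–Schwarz inequality for the form $G$, the squared length of the integral is at most
$$\varrho(X_1,X_2)\iint\nabla J(X_2-x)\cdot\nabla J(X_2-x')\,G(x,x')\,dx\,dx'.$$
As $G$ is independent of $X_2$, the double integral has expectation
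$$\sum_{|q|>1/r}\hat g(q)\hat\eta(q)^4|q|^{-2}\le2\kappa.$$
Since $|v_2|\le\ell$ under (2.4) and $\mathbb E\varrho(X_1,X_2)\preceq1$, the bound on $\mathcal I$ follows. ∎

*Proof of Theorem 3.* The difference between $R$ and its average over $X_1$ is $(\varphi_1-u_1)(X_1)$. Under (2.4), this is within $\ell$ of $e_1(X_1)$. The Efron–Stein inequality, the symmetry between the samples and Lemma 4 give
$${\rm Var}(R)\preceq L^{2+d/2}\le L^{7/2}.$$
This implies the first bound in (4.1).

Take $\varphi=\varphi_1$ and $r=L^{9/10}$. The function $e_1-\Pi_re_1$ has $O(L^{d/10})$ frequencies, so
$$\mathbb E\sup|e_1-\Pi_re_1|^2\preceq L^{d/10+2-d/2}\le\lambda^2L^{-2\gamma}.$$
Hence this supremum is at most $\lambda/4$ with the required probability. Under (2.4) we then have, for $|x-X_i|\le1$,
$$\big(|\varphi-u|(X_i)-\lambda\big)_+\le\big(|\Pi_re_1(x)|-\lambda/2\big)_+\le|\Pi_re_1(x)|^2/\lambda .$$
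So the sum in (4.1) is $\preceq\|\Pi_re_1\|_2^2/\lambda$. By Lemma 4, the last quantity has expectation $\preceq L^{3-4\gamma}$, and Markov's inequality applies.

Finally, $\|K\|_2^2\lesssim L^{4-d}$. Bernstein's inequality on a fine net shows that, with overwhelming probability, $|K*\mu|$ and $|K*\nu|$ are $\lesssim L^{2-d/2}\log n$ everywhere. Hoeffding's inequality, applied conditionally on $\mu$, gives the second bound in (4.2). ∎

## 5. Additivity of the remainder: two samples

We now prove Claim 1 of Theorem 2. Since $R$ is concentrated, it is enough to find *one* family of regular configurations on which it is nearly additive.

*Step 1: two ways of assembling the same slabs.* A *slab* is a copy of the subset $\{\sum_js_j\tau_j:0\le s_1\le1/4\}$ of $T$. Take slabs $S_k,A_k,A_k'$, $k\in\mathbb Z/2m\mathbb Z$.

- For each $k$, glue $S_k,A_k,S_{k+1},A'_k$ cyclically from left to right. This gives $2m$ *small* tori, which are copies of $T$.
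- Glue the cyclic sequences $(\dots,A_{k-1},S_k,A_k,S_{k+1},\dots)$ and $(\dots,A'_k,S_k,A'_{k-1},S_{k-1},\dots)$. This gives two *large* tori, which are copies of $\mathbb R^d/\Lambda'$.

In either family, each $S_k$ lies in two tori and every other slab lies in one. One passes from one family to the other by exchanging the right neighbours of the two copies of each $S_k$.

Choose integers $(s_k,a_k)_k$ uniformly among the vectors with sum $mn$ and all entries within $\sqrt n$ of $n/4$. Put $a'_k:=n-s_k-a_k-s_{k+1}$. Place $s_k,a_k,a'_k$ independent uniform $X$-points in $S_k,A_k,A'_k$. Place the $Y$-points independently by the same rule. Each small torus then has $n$ points of each kind, and each large torus has $mn$.

In a torus made of $j$ slabs, the vector of $X$-counts takes each value with probability $\lesssim n^{-(j-1)/2}$. Its entries are $n/4+O(\sqrt n)$, and the multinomial law gives such vectors probability $\gtrsim n^{-(j-1)/2}$. So the configuration in each torus has bounded density with respect to the i.i.d. law.

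Let $t$ be a vector normal to the faces of the slabs, of length $C_0\ell L^{1-d/2}$, where $C_0$ is a large constant. Translating all $Y$-points of a torus preserves the i.i.d. law. Hence, with probability $1-O(L^{-\gamma})$,
$$\text{all the tori are regular, and remain so when their $Y$-points are translated by }\pm t.\tag{5.1}$$

*Step 2: making the linear terms agree.* Let $\chi_j$, $j\in\mathbb Z^d$, be the characters of $T$. For a fixed large $\beta$, put
$$\varepsilon:=n^{-1/2}\sum_{\text{slabs }S}\ \sum_j(1+|j|)^{-\beta}\Big|\int_S\chi_j\,d(\mu-\nu)\Big|.$$
The variables $Z_{S,j}:=n^{-1/2}\int_S\chi_j\,d(\mu-{\rm Leb})$ have bounded first moments. Let $D:=(\log n)^{1/(2d)}$. With probability at least $1/2$,
$$\sum_{S,\,|j|\le D}|Z_{S,j}|\lesssim D^d,\qquad\sum_{S,\,|j|>D}|j|^{-\beta}|Z_{S,j}|\lesssim D^{d-\beta}.$$
Partition this event according to the values of $Z_{S,j}$, $|j|\le D$, rounded to precision $D^{-\beta}$. There are $\exp(O(D^d\log D))=n^{o(1)}$ parts.

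The $X$-data and the $Y$-data are independent copies. By the Cauchy–Schwarz inequality, they fall in the same part with probability $n^{-o(1)}$. In that case
$$\varepsilon\lesssim D^{d-\beta}.\tag{5.2}$$
Since $n^{-o(1)}\gg L^{-\gamma}$, some realization satisfies both (5.1) and (5.2). We fix it.

Divide each $S_k$ into three layers of equal width. Let $u,u'$ be the linearized potentials of any two tori containing $S_k$. We claim that
$$\Big|\sum_{\rm small}Q-\sum_{\rm large}Q\Big|\lesssim\varepsilon^2L^2,\qquad|u-u'|\lesssim\varepsilon L^{2-d/2}\ \text{ on the middle layer of }S_k.\tag{5.3}$$

The first difference is a quadratic form in $\mu-\nu$, whose kernel is a signed sum of the kernels $K$ of the tori. Every slab, and every adjacency of two slabs, occurs equally often in the two families. So the singularities of the Green functions cancel. On each product of two slabs, the derivatives of order $i\ge0$ of the kernel are therefore $O(L^{2-d-i})$.

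The same bounds hold for the kernel representing $(u-u')(x)$, when $x$ is in the middle layer. Indeed, the singularities cancel inside $S_k$, and all other slabs are at distance $\gtrsim L$ from $x$. Extending these kernels smoothly from the slabs to $T$ and expanding them in Fourier series gives (5.3).

*Step 3: counting alternating paths.* Call one of the two families the *source* and the other the *target*. Fix $S=S_k$. Label the two source tori containing it by 1 and 2. Let $p_1y,p_2y$ denote the optimal partners of a $Y$-point $y$ in these tori.

Call $y\in S$ *inner* if it is further than $\ell$ from the faces of $S$. For each inner $y$, draw an arc from $p_1y$ to $p_2y$. The arcs have length at most $2\ell$ and form disjoint directed cycles and paths. Both ends of a path lie within $2\ell$ of the faces. Call a path *crossing* if its ends are at opposite faces, and let $N$ be the number of such paths. We claim that
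$$N\preceq L^{d/2}.\tag{5.4}$$

Each crossing path has $\gtrsim L/\ell$ vertices in each layer. Consider boundedly many regular configurations containing the $X$-points of $S$. On each crossing path, select the vertex of a given layer that minimizes the sum of $(|\varphi-u|-\lambda)_+$ over these configurations. By (4.1), each configuration then satisfies
$$\sum_{\text{selected }x}|\varphi-u|(x)\lesssim N\lambda+\ell L^{2-\gamma}.\tag{5.5}$$

Let $F$ be the cost in torus 1 and $n_1$ its volume. Let $F^\pm,\varphi^\pm$ be the cost and potential after its $Y$-points are translated by $\pm t$. Let $\varphi^{(2)}$ be the potential of torus 2. Select vertices in the two outer layers so that (5.5) holds for $\varphi^\pm$ and $\varphi^{(2)}$.

On each path, the selected vertices bound a directed subpath, say from $x$ to $x'$. After changing the sign of $t$ if necessary, at least $N/2$ of these subpaths have $t\cdot(x'-x)\gtrsim|t|L$. The sums below run over these subpaths.

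In torus 1, reassign $y$ from $p_1y$ to $p_2y$ along all of them. Since $\varphi^{(2)}$ is a potential,
$$c(p_2y,y)-c(p_1y,y)\le\varphi^{(2)}(p_2y)-\varphi^{(2)}(p_1y).$$
So the cost grows by at most $\sum[\varphi^{(2)}(x')-\varphi^{(2)}(x)]$. The first marginal changes by $\sum(\delta_{x'}-\delta_x)$. The total displacement $V:=\sum_y(p_1y-y)$ changes by $\sum(x'-x)$.

Translate the $Y$-points by $t$ and apply (2.1) to this assignment:
$$F^++\sum[\varphi^+(x')-\varphi^+(x)]\le F+\sum[\varphi^{(2)}(x')-\varphi^{(2)}(x)]-t\cdot V-\sum t\cdot(x'-x)+\tfrac12n_1|t|^2 .$$
The unchanged matching gives $F^-\le F+t\cdot V+\frac12n_1|t|^2$. We add the two inequalities, so that $V$ cancels.

Translation affects $Q$ only through the term $\int K*\mu\,d\nu$. Thus $|F^\pm-F|\lesssim\ell^2L^2$ by (4.1) and (4.2). Using also (5.5) and the bound on $\sup|u|$, we obtain
$$C_0\,N\ell L^{2-d/2}\lesssim(1+C_0^2)\,\ell^2L^2+N\ell L^{2-d/2},$$
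with a constant independent of $C_0$. For large $C_0$ this proves (5.4).

*Step 4: gluing the matchings.* Label the target tori containing $S$ by 3 and 4. Torus 3 has the left neighbour of $S$ from torus 1 and the right neighbour from torus 2. Torus 4 has the other two neighbours.

We colour $Y$-points *left* or *right*. A left point is assigned to $p_1y$ in torus 3 and to $p_2y$ in torus 4, whenever it belongs to these tori. For a right point the roles are exchanged. The colours are chosen as follows.

- A non-inner point near a face of $S$, on either side of that face, gets the colour of the face.
- The inner points on a cycle are coloured left.
- Those on a non-crossing path get the colour of the face at its ends.
- On a crossing path we use the colours of its two ends, switching at one vertex of the middle layer. This vertex is selected so that (5.5) holds for tori 3 and 4.

We do this in every $S_k$. All other $Y$-points keep their partners.

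Every edge of the source matchings is now used exactly once, and every $Y$-point of each target torus has exactly one partner. An $X$-point of $S$ whose two source partners have the same colour is used once in torus 3 and once in torus 4. A switching vertex is used twice in one of them and not at all in the other. By (2.1), (5.3), (5.4) and (5.5),
$$\sum_{\rm target}F-\sum_{\rm source}F\le\sum_{\text{switching }x}|\varphi^{(3)}-\varphi^{(4)}|(x)\preceq\varepsilon L^2+L^{2-\gamma}.$$

Either family can be the source, so this bounds the absolute value of the left side. Subtract the linear terms using (5.3), and replace each remainder by its expectation using (4.1). Both families have total volume $2mn$, so
$$2mn\,|\bar R(\Lambda)-\bar R(\Lambda')|\preceq\varepsilon L^2+L^{2-\gamma}.$$
The power of $\log n$ hidden here does not depend on $\beta$. Since $\beta$ in (5.2) is arbitrary, Claim 1 follows. ∎

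## 6. Additivity of the remainder: one sample

Now let $\alpha=1$ and $d\ge2$. In high dimensions the fluctuations of $R$ are too large for the preceding argument. We bound the second differences of $R$ instead. The interaction of two replaced points is also estimated by Feng [11], for a central limit theorem. Here we need to identify its leading term.

**Theorem 4.** *Let $\omega$ be a sum of $n-2$ unit atoms, and let $R(x,z)$ be the remainder for $\mu=\omega+\delta_x+\delta_z$. Suppose that this measure satisfies (2.4). Suppose that the atoms of $\omega$ and the points $x,x',z,z'$ are distinct, and that no three of them in a ball of radius $10\ell$ are collinear. Put $D(y):=1+{\rm dist}(y,\{z,z'\})$. Then*
$$|R(x,z)-R(x',z)-R(x,z')+R(x',z')|\preceq D(x)^{1-d}+D(x')^{1-d}.$$

*Proof.* For $s\in(0,1)$, let $\varphi^1$ be a potential for $\omega+s\delta_x+(1-s)\delta_{x'}+\delta_z$. Let $\varphi^0$ be a potential for the same measure with $z'$ in place of $z$. Put
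$$h:=\varphi^1-\varphi^0,\qquad f:=K(\cdot-z)-K(\cdot-z').$$
By (2.1), the second difference of $F$ equals $\int_0^1(h(x)-h(x'))\,ds$. That of $Q$ equals $f(x)-f(x')$. Denote all $n+2$ sites by $X_i$ and put $h_i:=h(X_i)$. It is enough to prove that, after adding a constant to $h$,
$$|h_i-f(X_i)|\preceq D(X_i)^{1-d}\quad\text{uniformly in }s.\tag{6.1}$$

*Step 1: a discrete equation.* Let $\varphi^t:=\varphi^0+th$ for $t\in[0,1]$. Let $C_i(t)$ be the set of $y$ for which $c(X_j,y)-\varphi^t(X_j)$ is minimal at $j=i$. Since $\varphi^t$ is $\ell$-Lipschitz, $C_i(t)$ is a convex polytope within $4\ell$ of $X_i$.

At $t=0,1$, the volumes of the cells are the masses of the two measures. The constraints defining the cells are linear in $(y,t)$, so $C_i(t)\supset(1-t)C_i(0)+tC_i(1)$. By the Brunn–Minkowski inequality, the cells of $\omega$ have volume at least one, and those of $x,x'$ have positive volume. The cells of $z$ and $z'$ are never empty, and have volumes at least $t^d$ and $(1-t)^d$.

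Let $a_{ij}(t)$ be the area of the facet $C_i(t)\cap C_j(t)$ divided by $|X_i-X_j|$. The hyperplanes bounding a cell are pairwise nonparallel. So the usual formula for the derivative of its volume applies (see, e.g., [20]):
$$\frac d{dt}|C_i(t)|=\sum_ja_{ij}(t)(h_i-h_j).$$
With $a_{ij}:=\int_0^1a_{ij}(t)\,dt$, we get for every function $\zeta$
$$\sum_{i<j}a_{ij}(h_i-h_j)(\zeta(X_i)-\zeta(X_j))=\zeta(z)-\zeta(z').\tag{6.2}$$
Neighbouring sites are within $8\ell$ of each other, and cells have perimeter $\preceq1$. Hence $\sum_ja_{ij}|X_i-X_j|^2\preceq1$. Define the local energy
$$\Psi(y)^2:=\sum_{i:\,|X_i-y|\le100\ell}\ \sum_ja_{ij}(h_i-h_j)^2.$$

*Step 2: comparison with the Laplacian.* Let $H_t:=\sum_ih_i\mathbf 1_{C_i(t)}$ and $H:=\int_0^1H_t\,dt$. Each facet is orthogonal to $X_j-X_i$. So, for smooth $\zeta$,
$$\langle-\Delta H_t,\zeta\rangle=\sum_{i<j}a_{ij}(t)(h_j-h_i)\,(X_j-X_i)\cdot\big(\text{mean of }\nabla\zeta\text{ over }C_i(t)\cap C_j(t)\big).$$
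The scalar product differs from $\zeta(X_j)-\zeta(X_i)$ by the integral of $D^2\zeta$ against a measure of mass $\lesssim\ell|X_i-X_j|$, supported within $8\ell$ of $X_i$. By (6.2) and the Cauchy–Schwarz inequality,
$$\langle-\Delta H,\zeta\rangle=\zeta(z)-\zeta(z')+\int D^2\zeta:dS,\qquad|S|(B(y,1))\preceq\Psi(y),$$
for a matrix valued measure $S$. Normalizing $H$ to have mean zero, we obtain $H*\eta=f+D^2K*S$.

Next, the values $h_i$ at the sites within $5\ell$ of $y$ differ from each other by $\preceq\Psi(y)$. To see this, apply the Poincaré inequality for functions of bounded variation to $H_t$ on $B(y,25\ell)$, and integrate in $t$. This compares any two atoms of $\omega$ within $21\ell$ of $y$. Integrating only over $t\ge1/2$, or only over $t\le1/2$, compares them with $z$ or $z'$. Finally, by (6.2) and the maximum principle, $h(x)$ and $h(x')$ are convex combinations of values at other sites within $16\ell$ of them.

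Since $H*\eta(y)$ is an average of values $h_i$ with $|X_i-y|\le5\ell$, we conclude that
$$|h_i-f(y)|\preceq\Psi(y)+|D^2K*S|(y)\qquad\text{for }|y-X_i|\le1.\tag{6.3}$$
Let $\mathcal E$ be the left side of (6.2) for $\zeta=h$. Then $\Psi\lesssim\mathcal E^{1/2}$. By (6.3), $\mathcal E=h(z)-h(z')\preceq1+\mathcal E^{1/2}$. Hence $\Psi\preceq1$.

*Step 3: decay of the energy.* This is a large scale Lipschitz estimate in the spirit of Avellaneda and Lin [5]. For a radius $r\ge200\ell$, to be chosen, put
$$\Psi_r(y):=\Big(r^{-d}\int_{B(y,r)}\Psi^2\Big)^{1/2},\qquad M:=\sup_y\,(r+D(y))^{d-1}\Psi_r(y).$$
Suppose $D(y)\ge20r$. Use (6.2) with $\zeta=\theta^2(h-f(y))$, where $\theta$ is a cutoff equal to one on $B(y,2r)$ and supported in $B(y,3r)$. The resulting Caccioppoli inequality and (6.3) give
$$\Psi_r(y)^2\preceq r^{-d-2}\sum_{|X_i-y|\le4r}(h_i-f(y))^2\preceq r^{-d-2}\int_{B(y,5r)}\big(|f-f(y)|^2+\Psi^2+|D^2K*S|^2\big).$$

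On this ball, $|f-f(y)|\lesssim rD(y)^{1-d}$. For the part of $S$ inside $B(y,10r)$ we use (2.3). For the rest we use the pointwise bound on $D^2K$ together with
$$\int_T(1+|y-y'|)^{-d}D(y')^{1-d}\,dy'\lesssim D(y)^{1-d}\log n.\tag{6.4}$$
We obtain
$$(r+D(y))^{d-1}\Psi_r(y)\le P\,(1+M/r),$$
where $P\preceq1$ does not depend on $r$.

Choose $r:=2P+200\ell$. At points with $D(y)<20r$, the left side is $\preceq1$ by Step 2. It follows that $M\preceq1$, and hence $\Psi\preceq D^{1-d}$ everywhere. Now (6.3) and (6.4) imply (6.1). ∎

*Proof of Claim 2 of Theorem 2.* We interpolate between an independent and a periodic sample. A related interpolation is used for the periodization bias in homogenization [10].

Let $Z_{i,j}$, $1\le i\le n$, $0\le j<m$, be i.i.d. uniform on $\mathbb R^d/\Lambda'$. In lexicographic order, replace each $Z_{i,j}$ by $Z_{i,0}+j\tau_1$. The final configuration is the lift of an i.i.d. sample on $T$, and lifting multiplies both $F$ and $Q$ by $m$. So the expected remainder goes from $mn\bar R(\Lambda')$ to $mn\bar R(\Lambda)$. It suffices to show that each step changes it by $\preceq L^{1-d}$.

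We first check (2.4). Up to a bounded number of moved atoms, an intermediate configuration is the union of a lifted sample and an independent sample. One of the two has density at least $1/2$. With overwhelming probability, it is within $O(\log n)$ of the uniform measure of the same mass. The same is true of an auxiliary sample of the other type with that mass. Substituting the auxiliary sample gives a configuration that is entirely lifted or entirely independent. So (2.4) holds with overwhelming probability. The general position assumption of Theorem 4 holds almost surely.

Consider step $(i,j)$ with $j\ge1$. Let $R[a,b]$ be the remainder when the points with indices $(i,k)$, $k<j$, are at $a+k\tau_1$ and the point with index $(i,j)$ is at $b+j\tau_1$. For independent uniform $Z,Z'$, the change in expectation is
$$\mathbb E\big(R[Z,Z]-R[Z,Z']\big)=\tfrac12\,\mathbb E\big(R[Z,Z]-R[Z,Z']-R[Z',Z]+R[Z',Z']\big).$$
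Move the $j$ earlier points one at a time. This writes the last expression in parentheses as a sum of $j$ second differences, with
$$(x,x')=(Z+j\tau_1,\,Z'+j\tau_1),\qquad(z,z')=(Z+k\tau_1,\,Z'+k\tau_1).$$
Here ${\rm dist}(x,z)={\rm dist}(x',z')\gtrsim L$, while $x-z'$ and $x'-z$ are uniformly distributed. So the bound of Theorem 4 has expectation $\preceq L^{1-d}$. ∎

## 7. Concluding remarks

**1.** For $d\ge3$, one has $\mathfrak r(\mathbb Z^d)=\zeta_d(1)/(4\pi^2)$, where $\zeta_d(s)=\sum_{k\ne0}|k|^{-2s}$ is the analytically continued Epstein zeta function. On the standard three-dimensional torus, Theorem 1 therefore reads
$$n\,\mathbb EW_2^2(\mu_n,\nu_n)=c_{3,2}\,n^{1/3}-0.4515\ldots+o(1),$$
which is the value predicted in [9].

**2.** For $d=2$, write $\Lambda_0=({\rm Im}\,\tau)^{-1/2}(\mathbb Z+\tau\mathbb Z)$. Kronecker's limit formula gives
$$\mathfrak r(\Lambda_0)=-\frac1{2\pi}\log\big(2\pi\sqrt{{\rm Im}\,\tau}\,|\eta_D(\tau)|^2\big),$$
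where $\eta_D$ is the Dedekind function. This confirms the prediction of [7] for flat tori. It is classical that this expression is minimized by the hexagonal lattice. So the hexagonal torus has asymptotically the smallest expected matching cost among flat tori of unit area.

**3.** The constants $c_{d,\alpha}$ are defined as limits, and we have no closed form for them. For two samples and $d\ge4$, Section 5 would require concentration of $R$ at a scale $o(L^2)$, whereas the local fluctuations of the cost are expected to have order $L^{d/2}$. That case of (1.1) would seem to need an analogue of Theorem 4 that holds in expectation.

## References

1. M. Ajtai, J. Komlós, G. Tusnády. On optimal matchings. *Combinatorica* 4 (1984).
2. L. Ambrosio, F. Glaudo. Finer estimates on the 2-dimensional matching problem. *J. Éc. polytech. Math.* 6 (2019).
3. L. Ambrosio, F. Stra, D. Trevisan. A PDE approach to a 2-dimensional matching problem. *Probab. Theory Related Fields* 173 (2019).
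4. V. Armegioiu, M. Goldman, F. Grotto, D. Trevisan. Exact asymptotics for the 2D Euclidean random matching problem. arXiv:2609.08717.
5. M. Avellaneda, F.-H. Lin. Compactness methods in the theory of homogenization. *Comm. Pure Appl. Math.* 40 (1987).
6. F. Barthe, C. Bordenave. Combinatorial optimization over two random point sets. *Séminaire de Probabilités XLV* (2013).
7. D. Benedetto, E. Caglioti, S. Caracciolo, M. D'Achille, G. Sicuro, A. Sportiello. Random assignment problems on 2d manifolds. *J. Stat. Phys.* 183 (2021).
8. P. Buneman. A note on the metric properties of trees. *J. Combin. Theory Ser. B* 17 (1974).
9. S. Caracciolo, C. Lucibello, G. Parisi, G. Sicuro. Scaling hypothesis for the Euclidean bipartite matching problem. *Phys. Rev. E* 90 (2014).
10. N. Clozeau, M. Josien, F. Otto, Q. Xu. Bias in the representative volume element method: periodize the ensemble instead of its realizations. *Found. Comput. Math.* 24 (2024).
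11. S. Feng. Fluctuations of the quadratic matching cost on the flat torus: dimensions five and higher. arXiv:2610.14304.
12. S. Feng, G. Mordant. Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four. arXiv:2609.26597.
13. N. García Trillos, D. Slepčev. On the rate of convergence of empirical measures in ∞-transportation distance. *Canad. J. Math.* 67 (2015).
14. M. Goldman, M. Huesmann, F. Otto. Quantitative linearization results for the Monge–Ampère equation. *Comm. Pure Appl. Math.* 74 (2021).
15. M. Goldman, M. Huesmann, F. Otto. Almost sharp rates of convergence for the average cost and displacement in the optimal matching problem. arXiv:2312.07995.
16. M. Goldman, L. Koch, D. Trevisan. Large-scale regularity theory for optimal $p$-transport maps and application to concentration in the matching problem. arXiv:2611.25660.
17. M. Goldman, D. Trevisan. Convergence of asymptotic costs for random Euclidean matching problems. *Probab. Math. Phys.* 2 (2021).
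18. H. Hirai, K. Murota. M-convex functions and tree metrics. *Japan J. Indust. Appl. Math.* 21 (2004).
19. M. Huesmann, A. Wachtel. Asymptotic transportation cost of the optimal matching subject to different boundary conditions. arXiv:2611.17066.
20. J. Kitagawa, Q. Mérigot, B. Thibert. Convergence of a Newton algorithm for semi-discrete optimal transport. *J. Eur. Math. Soc.* 21 (2019).
21. V. Koltchinskii, K. Lounici. Normal approximation and concentration of spectral projectors of sample covariance. *Ann. Statist.* 45 (2017).
22. Y. Xu. Random matching between distinct distributions in two dimensions. arXiv:2610.40509.
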